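# Analytic Fronts and Singular Points for the Porous Medium Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the equation $\partial_t\rho=\Delta\rho^m$, $m>1$, Kienzler proved smoothness and stability of the pressure when its initial gradient is $\varepsilon$-close to a unit vector and $\varepsilon$ is small. He conjectured that the pressure is analytic. We prove the conjecture, with factorial stability estimates, for every $\varepsilon<1$, and we show that this range is optimal. The passage to large data rests on a regularity theorem for arbitrary solutions. Wherever the interface moves, its arrival time is semiconcave, and at each such point either the interface is smooth or the empty region has density zero. In dimensions $n\le3$ the moving interface is smooth at almost every time.

**Contents.** 1. The Porous Medium Equation. 2. The Dual Equation. 3. The Transformed Pressure Equation. 4. Linear Estimates. 5. Non-Linear Estimates.

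## 1. The Porous Medium Equation

### 1.1 Background

Fix $m>1$ and put $\kappa=m-1$. We study non-negative continuous distributional solutions of the porous medium equation (PME)
$$\partial_t\rho=\Delta\rho^m .$$
On the positivity set $\mathcal P=\{\rho>0\}$ the pressure $v=\frac m\kappa\rho^\kappa$ is smooth and satisfies
$$v_t=\kappa v\Delta v+|\nabla v|^2. \tag{1.1}$$
The boundary of $\mathcal P$ inside the domain of the solution is the interface $\mathcal I$. The equation is invariant under translations, rotations and the scalings $v\mapsto \tau R^{-2}v(\tau t,Rx)$.

For $n=1$ the position of the interface is semiconvex in time [CF1], and it is analytic after the waiting time [A1]. For $n\ge2$ the interface is Hölder continuous [CF2], but holes may close with infinite speed [AG]. For non-degenerate compactly supported data it eventually becomes Lipschitz [CVW], $C^{1,\alpha}$ [CW] and smooth [Ko]. Short time smoothness for regular data is proved in [DH, Ko].

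Kienzler [Ki, Theorem 1.1] considered Lipschitz initial pressures with $|\nabla v_0-e_n|\le\varepsilon$ on $\{v_0>0\}$, for a small unspecified $\varepsilon$. He showed that $v$ is smooth up to $\mathcal I$, that its level sets are analytic, and that
$$t^{k+|\alpha|}\,|\partial_t^k\partial_x^\alpha(\nabla v-e_n)|\le c(n,m,k,\alpha)\,\|\nabla v_0-e_n\|_{L^\infty(\{v_0>0\})}. \tag{1.2}$$
He conjectured that $v$ is analytic jointly in time and space. Analyticity of the transformed solution in the spatial variables alone is due to Koch; see [Ki, Remark 2.2]. Seis and Winkler [SW] extended Kienzler's result to doubly nonlinear equations.

Kienzler, Koch and Vázquez [KKV] proved that locally flat solutions are smooth. They conjectured that, off the initial support, flatness can be replaced by monotonicity in a cone of directions. This was recently proved by Liu, Wang and Zhou [LWZ].

### 1.2 Main Results

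For $0<\lambda\le1$ let $K_\lambda=\{a\in\mathbb R^n: a_n\ge\lambda,\ |a|\le1/\lambda\}$. Let $\mathcal K_\lambda$ be the class of Lipschitz functions $v_0\ge0$ on $\mathbb R^n$, not identically zero, with $\nabla v_0\in K_\lambda$ almost everywhere on $\{v_0>0\}$.

**1.1 Theorem.** *Let $v$ be the pressure of the solution on $(0,\infty)\times\mathbb R^n$ with initial pressure $v_0\in\mathcal K_\lambda$. Then $v|_{\mathcal P}$ is real analytic in $(t,x)$ and extends analytically across $\mathcal I$. There is $C=C(n,m,\lambda)$ such that on $\mathcal P$ we have $\partial_nv\ge1/C$ and*
$$|\partial_t^k\partial_x^\alpha(\nabla v-a)|\le \frac{C^{1+k+|\alpha|}\,k!\,\alpha!}{t^{k}\,\big(t(t+v)\big)^{|\alpha|/2}}\;\|\nabla v_0-a\|_{L^\infty(\{v_0>0\})}$$
*for all $a\in\mathbb R^n$, $k\in\mathbb N_0$ and $\alpha\in\mathbb N_0^n$. In particular, $\mathcal I$ and all positive level sets are analytic hypersurfaces.*

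**1.2 Corollary.** *Kienzler's theorem and his conjecture hold for every $\varepsilon<1$, with constants depending also on $1-\varepsilon$. For $\varepsilon=1$, both the analyticity of $\mathcal I$ and (1.2) can fail.*

**Proof:** For $\varepsilon<1$ take $\lambda=1-\varepsilon$ and $a=e_n$.

For $\varepsilon=1$ let $v_0=\int_0^{(x_n)_+}\min\{s,1\}\,ds$. The functions $f(t)(x_n)_+^2$ with $f'=(2\kappa+4)f^2$ are solutions. By comparison with them, the interface stays at $x_n=0$ up to a maximal time $t_*>0$. Comparison with a Barenblatt solution gives $t_*<\infty$. Hence $\mathcal I$ is not analytic.

Suppose that (1.2) holds for $k=0$, $|\alpha|=1$. For $t<t_*$ we have $\partial_nv=0$ at $x_n=0+$, since otherwise a Barenblatt solution placed below $v$ would move the interface at once. Thus $v(t_*,x)\le C(x_n)_+^2$, and the interface waits beyond $t_*$. This is a contradiction. ∎

The second theorem makes no assumption on the data. Let $\rho$ be a solution on any cylinder $(T_1,T_2)\times\Omega$. We call a point $(t_0,x_0)\in\mathcal I$

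- *moving* if $\rho(t_1,\cdot)$ vanishes near $x_0$ for some $t_1<t_0$;
- *regular* if, near it, $v$ is the positive part of a smooth function with non-zero spatial gradient;
- *singular* if it is moving but not regular.

For continuous initial data, every interface point outside the initial support is moving, by Corollary 2.2 below.

**1.3 Theorem.** *Let $\rho$ be any solution on $(T_1,T_2)\times\Omega$, and let $\Sigma$ be its set of singular points.*

1. *Near each moving point, $\mathcal P=\{t>h(x)\}$, where $h$ is Lipschitz and $h-C|x|^2$ is concave for some $C$.*
2. *If $(t_0,x_0)\in\Sigma$, there are $C,\gamma>0$ such that, for all small $r$, the set $\{x\in B_r(x_0):\rho(t_0,x)=0\}$ lies within distance $Cr^{1+\gamma}$ of a hyperplane.*
3. *$\Sigma$ is countably $(n-1)$-rectifiable, and it is discrete if $n=1$. If $n\ge2$, the set of times of singular points is $\mathcal H^{(n-1)/2}$-null. If $n\ge3$, then $\mathcal H^{n-3}(\Sigma\cap\{t=t_0\})=0$ for almost every $t_0$.*

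*In particular, for $n\le3$ there are no singular points at almost every time.*

Two plane fronts colliding head-on show that the dimension $n-1$ cannot be lowered. We do not know whether the last assertion holds for $n\ge4$.

Part 2 contains the cone theorem of [LWZ], because cone monotonicity puts a cone into the empty region. It needs much less: the empty region need only have positive upper density at one point and one time. The qualitative smoothness in Theorem 1.1 could also be deduced from [LWZ]. The joint analyticity, the stability estimate for large data and Theorem 1.3 appear to be new.

The proof of Theorem 1.3 integrates the equation in time, as Duvaut [Du] did for the Stefan problem. It then follows Caffarelli's plan for the obstacle problem [C1, C2]. The main point is the estimate $D^2_{t,x}W\ge-CW_t$ for $W=\int\rho^m\,dt$. Part 3 is modelled on the generic regularity theory in [FRS]. The arrival time of the related Hele-Shaw flow is studied in [CKM].

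For Theorem 1.1 we use the von Mises transformation, as in [Ko, Ki]. Write $y=(y',z)\in\overline H=\mathbb R^{n-1}\times[0,\infty)$ and define $w$ by
$$v(t,y',w(t,y))=z\qquad(z>0),$$
and by continuity at $z=0$. Define $w_0$ from $v_0$ in the same way. Then $\nabla w=\Theta(\nabla v)$, where $\Theta(a)=(-a',1)/a_n$ is an involution. Put $Q(p)=(1+|p'|^2)/p_n$, and write $Q$ also for $Q(\nabla w)$. The chain rule gives
$$v_t=-w_t/w_z,\qquad |\nabla v|^2=Q/w_z,\qquad w_z\Delta v=\partial_zQ-\Delta'w.$$
So (1.1) becomes the transformed pressure equation (TPE)
$$w_t=\kappa z(\Delta'w-\partial_zQ)-Q=zA^{ij}(\nabla w)w_{ij}-Q(\nabla w), \tag{1.3}$$
where $A(p)\xi\cdot\xi=\kappa\big(|\xi'-\xi_np'/p_n|^2+\xi_n^2/p_n^2\big)$.

**1.4 Theorem.** *Let $v_0\in\mathcal K_\lambda$, $p\in\Theta(K_\lambda)$ and $\varepsilon=\|\nabla w_0-p\|_{L^\infty(H)}$. Then $w$ is a smooth solution of the TPE on $(0,\infty)\times\overline H$. With $C=C(n,m,\lambda)$, it satisfies $1/C\le w_z\le C$ and*
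$$|\partial_t^k\partial_y^\alpha(\nabla w-p)|\le C^{1+k+|\alpha|}\,k!\,\alpha!\;t^{-k}\big(t(t+z)\big)^{-|\alpha|/2}\,\varepsilon .$$

**Proof of Theorem 1.1:** Replacing $a$ by the nearest point of the convex set $K_\lambda$, we may assume $a\in K_\lambda$. Let $p=\Theta(a)$. Then $\varepsilon\le C\|\nabla v_0-a\|_{L^\infty(\{v_0>0\})}$ and $\varepsilon\le C$.

The class $\mathcal K_\lambda$ is invariant under $v_0\mapsto v_0(R\,\cdot)/R$, so it suffices to consider $t=1$. Fix $y_0\in\overline H$, put $\omega_0=\sqrt{1+z_0}$, and set
$$\hat w(t,y)=\omega_0^{-1}\big(w(t,y_0+\omega_0y)-w(1,y_0)\big).$$
By Theorem 1.4, $\nabla\hat w$ extends holomorphically to a polydisc of fixed radius about $(1,0)$. On it $|\nabla\hat w-p|\le C\varepsilon$ and $\operatorname{Re}\hat w_z\ge1/C$. By (1.3), $\hat w_t$ is holomorphic and bounded on a smaller polydisc, and hence so is $\hat w$.

The implicit function theorem solves $\hat w(t,x',z)=x_n$ for $z$ on a polydisc of fixed radius. This extends the correspondingly rescaled pressure holomorphically, with
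$$|\nabla v-a|=|\Theta(\nabla w)-\Theta(p)|\le C\varepsilon.$$
Cauchy's estimates finish the proof. ∎

Theorem 1.3 is proved in Section 2, and Theorem 1.4 in Sections 3–5.

## 2. The Dual Equation

### 2.1 Known Results

We use comparison with Barenblatt solutions and the following facts.

**(F1)** Solutions are locally Hölder continuous, with bounds depending only on local bounds for $\rho$. They are equicontinuous up to the initial time if their initial data are [DF, DB]. For initial pressures of at most linear growth, the Cauchy problem has a unique global solution, and the comparison principle holds [BCP, DK, V].

**(F2)** On compact subsets of the domain,
$$2v_t\ge|\nabla v|^2-Cv\qquad\text{in }\mathcal P.$$
This is the local Aronson–Bénilan estimate of [LNVV]; see [AB] for the Cauchy problem. It is proved there for positive solutions, with $C$ depending only on $n$, $m$, the domains and $\sup v$. It passes to all solutions by raising the data on the boundary of a cylinder and taking the limit.

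**(F3)** Call $v$ *$\delta$-flat* if $(t+x_n-\delta)_+\le v\le(t+x_n+\delta)_+$ on $(-1,0]\times B_1$. By [KKV, Theorem 1] there is $\delta_0>0$ such that, for $\delta\le\delta_0$, the following holds in $(-\frac12,0]\times B_{1/2}$. The interface is smooth, $v$ is smooth up to it, and $|\partial_t^k\partial_x^\alpha\nabla(v-x_n-t)|\le C_{k,\alpha}\delta$ on $\mathcal P$.

Flatness is stable. If $v$ is $\delta/2$-flat, $|\tilde v-v|\le\delta/4$, and $\tilde v=0$ where $t+x_n\le-3\delta/4$, then $\tilde v$ is $\delta$-flat.

We shall integrate (F2) along segments. This is legitimate: if a continuous non-negative function has derivative at least $-M\le0$ wherever it is positive, then it has this property in the sense of distributions. It follows that locally $e^{Ct}v$ is non-decreasing in $t$, and that
$$v(t,x)\le v(s,\bar x)+C(s-t)+\frac{|x-\bar x|^2}{2(s-t)}\qquad(t<s). \tag{2.1}$$

### 2.2 A Comparison Lemma

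Let $Z=[t_1,t_2]\times\overline B_R(x_0)$, and suppose that $\rho(t_1,\cdot)=0$ on $\overline B_R(x_0)$. We allow $t_1$ to be the initial time if $\rho$ is continuous up to it. Define
$$W(t,x)=\int_{t_1}^t\rho^m(s,x)\,ds .$$
Integrating the PME in time gives
$$W_t=\rho^m,\qquad \Delta W=\rho .$$
So $W$ solves the dual equation $W_t=(\Delta W)^m$. Since positivity persists in time, $\{W>0\}=\mathcal P$ in $Z$. By elliptic regularity, $\nabla W$ and $D_x^2W$ are continuous in the interior, and $W$ is smooth in $\mathcal P$.

Put $L_\rho u=u_t-m\rho^\kappa\Delta u$. In $\mathcal P$ we have
$$L_\rho W=-\kappa\rho^m,\qquad L_\rho\,\partial_EW=0\quad\text{for every }E\in\mathbb R^{1+n}.$$

The next lemma adapts Caffarelli's almost positivity argument [C2].

**2.1 Lemma.** *There is $\mu=\mu(n,m,R,t_2-t_1)>0$ with the following property. Let $u\in C(Z)$ be a classical subsolution of $L_\rho$ in $Z\cap\mathcal P$, with $u\le0$ on $Z\setminus\mathcal P$. If $u+W\le\mu$ on $Z$, then $u+W\le0$ on $[t_1,t_2]\times B_{R/2}(x_0)$.*

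**Proof:** Let $\sigma=2m/\kappa$, so that $\sigma-2=\sigma/m$, and let $\nu=\sigma(\sigma+n-2)$. For $x_1\in B_{R/2}(x_0)$ put
$$\varphi=\nu^{-1}e^{\nu(t-t_2)}|x-x_1|^\sigma.$$
Young's inequality gives
$$L_\rho\varphi=e^{\nu(t-t_2)}\big(|x-x_1|^\sigma-m\rho^\kappa|x-x_1|^{\sigma/m}\big)\ge-\kappa\rho^m=L_\rho W .$$
Thus $\Psi=u+W-\varphi$ is a subsolution in $\mathcal P$. It is non-positive off $\mathcal P$, in particular on the bottom of $Z$. It is non-positive on the lateral boundary if $\mu=\nu^{-1}e^{\nu(t_1-t_2)}(R/2)^\sigma$.

Hence $\Psi-\eta(t-t_1)$ has no positive maximum for any $\eta>0$. So $\Psi\le0$. Evaluate this at $x=x_1$. ∎

Taking $u=0$ and rescaling $Z$ to the unit cylinder gives a form of the finite speed of propagation.

**2.2 Corollary.** *There is $c_0=c_0(n,m)>0$ such that $(t_2-t_1)\sup_Zv\le c_0R^2$ implies $\rho=0$ on $[t_1,t_2]\times B_{R/2}(x_0)$.*

### 2.3 Convexity Estimate

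Let $X_0=(t_0,x_0)$ be a moving point. Choose $t_1<t_0<t_2$ and $R$ such that $\rho(t_1,\cdot)=0$ on $\overline B_{2R}(x_0)$, a ball contained in $\Omega$. Then $\rho$ vanishes there at earlier times too. So $W$, extended by zero, solves the dual equation in a neighbourhood of $Z$.

**2.3 Proposition.** *On $(t_1,t_2)\times B_{R/2}(x_0)$ we have, in the sense of distributions,*
$$|\nabla W|\le CW_t,\qquad D^2_{t,x}W\ge-CW_t\,\mathrm{Id}.$$

**Proof:** Since $e^{Ct}v$ is non-decreasing, $W\le K\rho^m$ on $Z$ for some $K$. Suppose that $u$ is a subsolution as in Lemma 2.1 and that $u\le M$. Applying the lemma to $\mu u/M-K\rho^m$ gives
$$u\le CM\rho^m\qquad\text{on }[t_1,t_2]\times B_{R/2}(x_0). \tag{2.2}$$
The functions $\pm\partial_iW$ are bounded solutions that vanish off $\mathcal P$. This proves the first estimate.

For the second we begin with a crude bound near $Z$. If $E=(\tau,e)$, then
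$$\partial_E^2W=(\tau^2\partial_t+2\tau e\cdot\nabla)\rho^m+\partial_e^2W .$$
The last term is at least $-C|e|^2$. In $\mathcal P$, (F2) bounds the first term by
$$\rho\,(\tau^2v_t+2\tau e\cdot\nabla v)\ge\rho\,\big(\tfrac12\tau^2|\nabla v|^2-C\tau^2-2|\tau||e||\nabla v|\big)\ge-C|E|^2 .$$
This term is a directional derivative of $\rho^m$, so the bound holds in the sense of distributions. Hence, for small $E$,
$$u(X):=2W(X)-W(X+E)-W(X-E)\le M|E|^2\qquad\text{on }Z.$$

Off $\mathcal P$ we have $W(X)=0$, so $u\le0$ there. Write $\rho_\pm=\rho(X\pm E)$. The convexity of $s\mapsto s^m$ gives
$$u_t=2\rho^m-\rho_+^m-\rho_-^m\le m\rho^\kappa(2\rho-\rho_+-\rho_-)=m\rho^\kappa\Delta u .$$
So (2.2) yields $u\le C|E|^2\rho^m$. Let $|E|\to0$. ∎

**Proof of Theorem 1.3, part 1:** By the first estimate, $W$ is non-decreasing in the directions $(C|e|,e)$. Therefore $\mathcal P=\{t>h(x)\}$ near $X_0$, with $h$ Lipschitz.

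Over a small ball about $x_0$, the level sets $\{W=\ell\}$ with small $\ell>0$ are smooth graphs $t=h_\ell(x)$. They satisfy $|\nabla h_\ell|\le C$ and $h_\ell\to h$ as $\ell\to0$. Differentiating $W(h_\ell(x),x)=\ell$ twice in a unit direction $e$ gives
$$\partial_e^2h_\ell=-\partial_E^2W/W_t\le C,\qquad E=(\partial_eh_\ell,e).$$
So $h-C_1|x|^2$ is concave for some $C_1>0$. ∎

### 2.4 Regular Points

By semiconcavity, the limit
$$h_0(x)=\lim_{r\downarrow0}\frac{h(x_0+rx)-t_0}r$$
exists locally uniformly. It is concave and positively homogeneous of degree one, and $h(x_0+x)\le t_0+h_0(x)+C_1|x|^2$ for small $x$.

**2.4 Proposition.** *If $h_0(e_*)>0$ for some $e_*$, then $X_0$ is regular.*

**Proof:** *Step 1: blow-up.* For small $r$, $v$ vanishes at $(t_0+2r,\,x_0+3re_*/h_0(e_*))$. By (2.1), $v\le Cr$ within distance $r$ of $X_0$. So the solutions $v_r(X)=v(X_0+rX)/r$ are locally bounded as $r\to0$.

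By (F1), along a sequence they converge locally uniformly to a solution $\bar v$ on $\mathbb R^{1+n}$, with density $\bar\rho$. The functions $W_r(X)=r^{-2-1/\kappa}W(X_0+rX)$ converge to $\overline W=\int_{-\infty}^t\bar\rho^m\,ds$. Proposition 2.3 gives $D^2W_r\ge-Cr\,\partial_tW_r$. Hence $\overline W$ is convex on $\mathbb R^{1+n}$.

*Step 2: the zero set of $\overline W$ is the cone $\mathcal C=\{t\le h_0(x)\}$.* It clearly contains $\mathcal C$. If it were larger, then by convexity it would have an interior point $(t',x')$ with $t'>h_0(x')$.

Then $\bar v$ vanishes on a cylinder $[-T,t']\times\overline B_\delta(x')$. For large $T$, the $v_r$ vanish on its bottom. Corollary 2.2 gives $v_r(t',x')=0$ for small $r$ in the sequence. Hence $h_0(x')\ge t'$, a contradiction.

*Step 3: $h_0$ is linear.* Let $h_0(e)>0$. Put $E=-(h_0(e),e)$ and $u=\partial_E\overline W$. The convex function $\overline W$ vanishes on the ray spanned by $-E$, so $u\ge0$ everywhere.

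We claim that $u$ has a zero outside $\mathcal C$. Suppose not. Take $Z=[-T,1]\times\overline B_1$ with $\bar\rho(-T,\cdot)=0$ on $\overline B_1$, and let $\mu$ be given by Lemma 2.1. Choose $\delta>0$ with $\delta\bar\rho^m\le\mu/2$ on $Z$. On the compact set $Z\cap\{\overline W\ge\mu/2\}$, $u$ has a positive minimum. So for large $K$,
$$\delta\bar\rho^m-Ku+\overline W\le\mu\qquad\text{on }Z .$$
The lemma gives $Ku\ge\delta\overline W_t$ near the origin. Thus $\overline W$ is non-increasing there in the direction $(h_0(e)+\delta/K,\,e)$. This direction therefore lies in $\mathcal C$, which is false. The claim follows.

Let $(t',x')\notin\mathcal C$ be a zero of $u$. The slices $\{x:h_0(x)<t\}$ increase with $t$. They are connected, because $h_0(x-se_*)\le h_0(x)-sh_0(e_*)$ for $s>0$. The strong maximum principle for $L_{\bar\rho}$ gives $u=0$ for $t\le t'$.

Take $Y\in\mathcal C$ with time component below $t'$. The time component of $E$ is negative, so $Y+sE\in\mathcal C$ for all $s>0$. Hence $E\in\mathcal C$, that is, $h_0(e)+h_0(-e)\ge0$. By concavity, equality holds.

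The vectors $e$ with $h_0(e)+h_0(-e)=0$ form a subspace on which $h_0$ is linear. This subspace contains the non-empty open set $\{h_0>0\}$. So $h_0(x)=q\cdot x$ with $q\ne0$.

*Step 4: flatness.* A convex function that vanishes on a hyperplane is constant in all directions parallel to it. So $\overline W$ depends only on $t-q\cdot x$. The relations $\overline W_t=\bar\rho^m$ and $\Delta\overline W=\bar\rho$ give $|q|^2\partial_t\bar\rho^m=\bar\rho$ outside $\mathcal C$. Therefore
$$\bar v=|q|^{-2}(t-q\cdot x)_+ .$$
After a rotation and a scaling of time and pressure, this is $(t+x_n)_+$.

Both $v_r$ and their interfaces converge locally uniformly. So for any $\delta>0$, some $v_r$ is $\delta$-flat about the point $(\frac18,-\frac18e_n)$. By (F3), $X_0$ is regular. ∎

### 2.5 Singular Points

Let $S$ be the set of $x$ in a small closed ball about $x_0$ for which $(h(x),x)$ is singular. It is compact, since the regular points form a relatively open set. By Proposition 2.4, for $x\in S$ and all nearby $\bar x$,
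$$h(\bar x)\le h(x)+C_1|\bar x-x|^2 . \tag{2.3}$$
In particular,
$$|h(x)-h(\bar x)|\le C_1|x-\bar x|^2\qquad(x,\bar x\in S). \tag{2.4}$$

**Proof of Theorem 1.3, part 2:** For $x\in S$ and small $r$, put
$$F=\{\bar x\in B_r(x):h(\bar x)\ge h(x)-C_1r^2\}.$$
This set contains the empty region in $B_r(x)$ at time $h(x)$. By (2.4) it also contains $S\cap B_r(x)$.

Since $h-C_1|\cdot-x|^2$ is concave, $h\ge h(x)-2C_1r^2$ on the convex hull of $F$. Suppose that this hull contains a ball $\overline B_s(\bar x)$. The ball is empty at time $h(x)-2C_1r^2$. By (2.3), its centre is occupied at time $h(x)+2C_1r^2$. Between these times $v\le Cr^{2\gamma}$ on the ball, where $2\gamma$ is a Hölder exponent of $v$.

Corollary 2.2 forces $s^2\le Cr^{2+2\gamma}$. By John's theorem, the width of a convex set is at most a dimensional multiple of its inradius. So $F$ lies within $Cr^{1+\gamma}$ of a hyperplane $\Pi(x,r)$ through $x$. The constants are uniform for $x\in S$. ∎

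**Proof of Theorem 1.3, part 3:** If $n=1$, we have just shown that $S\cap B_r(x)\subset \overline B_{Cr^{1+\gamma}}(x)$, so $S$ is finite. Let $n\ge2$.

*Covering numbers.* For fixed $\vartheta\in(0,1)$ and all small $r$, the set $S\cap B_r(x)$ is covered by $C_n\vartheta^{1-n}$ balls of radius $\vartheta r$ centred in $S$. Iterating with a small $\vartheta$, we cover $S$ by $Cr^{1-n-\gamma/4}$ balls of radius $r$.

*Rectifiability.* Let $r_j=2^{-j}$. Let $S_j$ be the set of $x\in S$ for which the angle between $\Pi(x,r_j)$ and $\Pi(x,r_{j+1})$ exceeds $r_j^{\gamma/2}$. For such $x$, the set $S\cap B_{r_{j+1}}(x)$ lies within $Cr_j^{1+\gamma/2}$ of an $(n-2)$-plane.

Thus $S_j$ is covered by $Cr_j^{1-n-\gamma/4-(n-2)\gamma/2}$ balls of radius $r_j^{1+\gamma/2}$. This gives
$$\mathcal H^{n-1}_\infty(S_j)\le Cr_j^{\gamma/4}.$$
So $\mathcal H^{n-1}$-almost every $x\in S$ lies in only finitely many $S_j$.

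At such a point the planes $\Pi(x,r_j)$ converge. Hence there are $\delta>0$ and a unit vector $e$, taken from a fixed finite set, such that
$$|(\bar x-x)\cdot e|\le\tfrac12|\bar x-x|\qquad\text{for all }\bar x\in S\cap B_\delta(x).$$
For given $e$ and $\delta$, these points form a compact set that is locally contained in a Lipschitz graph. So $S$ is the union of an $\mathcal H^{n-1}$-null set and countably many compact pieces of Lipschitz graphs. Since $h$ is Lipschitz, $\Sigma$ is countably rectifiable.

*Singular times.* Parametrise one piece by a compact set $P\subset\mathbb R^{n-1}$, and regard $h$ as a function on $P$. Let $\xi$ be a density point of $P$, let $k\in\mathbb N$, and let $\bar\xi\in P$ be close enough to $\xi$. Then $\xi$ and $\bar\xi$ are joined by a chain in $P$ of $k$ steps, each of length at most $3|\xi-\bar\xi|/k$. By (2.4),
$$|h(\xi)-h(\bar\xi)|\le C|\xi-\bar\xi|^2/k.$$

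Let $\eta>0$. By Vitali's theorem, the piece is covered, up to a null set, by sets $E_i\subset S$ of diameter at most $d_i$ with
$$\sum d_i^{n-1}\le C,\qquad \operatorname{osc}_{E_i}h\le\eta d_i^2 .$$
By (2.4), a null subset of $S$ has a cover with $\sum d_i^{n-1}\le\eta$ and $\operatorname{osc}_{E_i}h\le C_1d_i^2$. In both cases the sums
$$\sum(\operatorname{osc}_{E_i}h)^{(n-1)/2}\qquad\text{and}\qquad\sum d_i^{\,n-3}\operatorname{osc}_{E_i}h$$
tend to zero with $\eta$.

The first sum bounds the $\frac{n-1}2$-dimensional Hausdorff content of the image under $h$. For $n\ge3$, the second bounds the upper integral over $t$ of the $(n-3)$-dimensional content of the slices $\{h=t\}$. Countably many sets $S$ cover the projection of $\Sigma$, so the proof is complete. ∎

## 3. The Transformed Pressure Equation

From now on $v_0\in\mathcal K_\lambda$. The constants $c,C$ depend only on $n,m,\lambda$ unless indicated otherwise.

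### 3.1 Geometry of the Front

The function $v_0$ is non-decreasing in the directions of the cone $\Gamma=\{e:|e'|\le\lambda^2e_n\}$. By comparison, so is $v(t,\cdot)$. Moreover,
$$v_0(x+se_n)\ge v_0(x)+\lambda s\qquad(x\in\operatorname{supp}v_0,\ s>0). \tag{3.1}$$
So $w_0$ is well defined and Lipschitz, with $\nabla w_0=\Theta(\nabla v_0)$ almost everywhere.

By (3.1), $v_0$ has a zero $x_0$ with $|x-x_0|\le v_0(x)/\lambda$. The function $f(t)(|\cdot-x_0|^2+R^2)$, with $f'=(2n\kappa+4)f^2$ and $f(0)=1/(\lambda R)$, is a supersolution that lies above $v_0$ initially. Choosing $R=|x-x_0|+Ct$ gives
$$v(t,x)\le C(v_0(x)+t). \tag{3.2}$$
By (3.2) and (F1), locally uniform convergence of data in $\mathcal K_\lambda$ implies locally uniform convergence of the solutions on $[0,\infty)\times\mathbb R^n$.

If $v_0(x)=0$, then $v_0=0$ on $B_{cR}(x-Re_n)$ for every $R>0$. Corollary 2.2 and (3.2) show that
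$$v_0(x)=0\quad\Longrightarrow\quad v(t,x-Cte_n)=0. \tag{3.3}$$

If $x\in\operatorname{supp}v_0$, then $v_0\ge cR$ on $B_{cR}(x+Re_n)$ for every $R>0$. A Barenblatt solution placed below $v_0$ on this ball covers $x$ by time $CR$. Hence $v(t,x)>0$ for all $t>0$.

Consequently every interface point $(t_0,x_0)$ with $t_0>0$ is moving. Since $v(t_0,\cdot)=0$ on $x_0-\Gamma$, Theorem 1.3 shows that it is regular. Cone monotonicity then gives $\partial_nv>0$ on $\mathcal I$.

In $\mathcal P$, the function $\partial_nv\ge0$ solves a linear parabolic equation. By the strong maximum principle it is positive there as well.

### 3.2 Uniform Smoothness

**3.1 Proposition.** *The function $w$ is smooth on $(0,\infty)\times\overline H$ and continuous up to $t=0$, where it equals $w_0$. It satisfies $w_z\ge c$ and*
$$|\partial_t^k\partial_y^\alpha w|\le C_{k,\alpha}\,t^{-k}\big(t(t+z)\big)^{(1-|\alpha|)/2}\qquad(k+|\alpha|\ge1).$$

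**Proof:** We first show that, whenever $(1,0)\in\mathcal P$,
$$\partial_nv(1,0)\ge c,\qquad|\partial_t^k\partial_x^\alpha v(1,0)|\le C_{k,\alpha}\big(1+v(1,0)\big)^{(1-|\alpha|)/2}\quad(k+|\alpha|\ge1). \tag{3.4}$$
Suppose that one of these estimates degenerates along a sequence of solutions $v_j$. Put $N_j=v_j(0,0)$. We pass to subsequences freely.

*Case 1: $N_j$ is bounded.* By (3.3), $v_j(0,Ce_n)>0$. So the data converge to an element of $\mathcal K_\lambda$, and $v_j$ converges to the corresponding solution $v$.

Suppose that $v=0$ on $[0,t']\times B_{2s}(x')$. By (3.1), $v_j(0,\cdot)=0$ on $\overline B_s(x')$ for large $j$. Corollary 2.2 then gives $v_j=0$ on $[0,t']\times B_{s/2}(x')$. Thus $v_j$ eventually vanishes on each compact subset of the interior of $\{v=0\}$. In particular, $(1,0)$ is not in this interior.

If $v(1,0)>0$, the convergence is smooth near $(1,0)$, and $\partial_nv(1,0)>0$. Otherwise $(1,0)$ is a regular point of $v$. After applying a fixed symmetry, $v$ is then $\delta/2$-flat, with $\delta$ as small as we like and with our point interior to the half-size cylinder. For large $j$, $v_j$ is $\delta$-flat. So (F3) and (1.1) bound the derivatives of $v_j$ at $(1,0)$, and keep $\partial_nv_j$ away from zero. Both alternatives are contradictions.

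*Case 2: $N=N_j\to\infty$.* The solutions $V(t,x)=v_j(Nt,Nx)/N$ have data in $\mathcal K_\lambda$ and satisfy $V(0,0)=1$. By equicontinuity, $\frac12\le V\le2$ on $[0,c]\times B_{2c}$.

There $U=V^{m/\kappa}$ solves the uniformly parabolic equation $U_t=\kappa V\Delta U$. The barriers $U(0,\bar x)\pm C(|x-\bar x|^2+Ct)^{1/2}$ give
$$|V(t,x)-V(0,\bar x)|\le C(|x-\bar x|+\sqrt t)\qquad(x,\bar x\in B_c,\ t\le c).$$
Hence the functions $\tilde v_j(t,x)=N^{-1/2}\big(v_j(t,\sqrt Nx)-N\big)$ obey the same bound on cylinders that exhaust $[0,2]\times\mathbb R^n$. They solve
$$\tilde v_t=\kappa(1+N^{-1/2}\tilde v)\Delta\tilde v+N^{-1/2}|\nabla\tilde v|^2 .$$

By interior parabolic estimates, they converge smoothly for $t>0$ to a solution of $\tilde v_t=\kappa\Delta\tilde v$ of linear growth. Its initial value has $\partial_n\tilde v\ge\lambda$, so the same holds at $t=1$. Since $v_j(1,0)/N\to1$, this is again a contradiction.

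This proves (3.4). Translation, scaling and implicit differentiation now show that $w$ is defined on all of $(0,\infty)\times\overline H$ and satisfies the stated bounds. In particular $|w_t|\le C\sqrt{1+z/t}$, so $w$ has a locally uniform limit as $t\to0$. By the continuity of $v$, this limit is $w_0$. ∎

### 3.3 Function Spaces

Put $\omega=\sqrt{1+z}$. For $X=(t,y)$ and $\bar X=(\bar t,\bar y)$, we use the explicit form of the intrinsic distance of [DH, Ko],
$$D(X,\bar X)=\sqrt{|t-\bar t|}+\frac{|y-\bar y|}{\sqrt z+\sqrt{\bar z}+\sqrt{|y-\bar y|}} .$$
Define the submultiplicative norms
$$\|f\|_Z=\sup_Z|f|+\sup_{X\ne\bar X\in Z}\frac{|f(X)-f(\bar X)|}{D(X,\bar X)^{1/2}} .$$
We omit the subscript when $Z=[1,2]\times\overline H$.

If $D\le1$, then $|y-\bar y|\le C\omega D$. Hence, for convex $Z$ and $0<\eta<1$,
$$\|f\|_Z\le\eta\sup_Z(|f_t|+\omega|\nabla f|)+C_\eta\sup_Z|f| . \tag{3.5}$$
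Finally, put
$$Ju=\Big(\nabla u,\ \frac z\omega D_y^2u\Big),\qquad Z_i(y_0)=[\tfrac12,2]\times\{y\in\overline H:|y-y_0|\le i\,\omega(y_0)\}\quad(i=1,2).$$

## 4. Linear Estimates

Let $w$ and $\tilde w$ come from two data in $\mathcal K_\lambda$. Define
$$Lu=u_t-zA^{ij}(\nabla w)u_{ij}-b\cdot\nabla u,$$
$$b=\int_0^1\big(z\tilde w_{ij}\nabla_pA^{ij}-\nabla_pQ\big)\big(s\nabla w+(1-s)\nabla\tilde w\big)\,ds .$$
Then $L(w-\tilde w)=0$. For $\tilde w=w$, the operator $L$ is the linearisation of the TPE at $w$.

Proposition 3.1 gives the following properties.

- The matrix $A$ is bounded and uniformly positive.
- On $\{z=0\}$ we have $b_n\ge c$.
- For $0<t\le2$ we have $|b|\le Ct^{-1/2}\omega$.
- On $[\frac12,2]\times\overline H$, the entries $f$ of $A$ and of $b/\omega$ satisfy $|f|+|f_t|+\omega|\nabla f|\le C$.

### 4.1 Local Estimates

We use the boundary Schauder estimate of [DH], in the variable coefficient form of [FP, Section 3]. It concerns operators $\partial_t-zA^{ij}\partial_{ij}-b\cdot\nabla$ on a bounded cylinder. The coefficients are Hölder continuous with respect to $D$, $A$ is uniformly positive, and $b_n\ge c$ on $\{z=0\}$. If $u$ has zero initial value, the estimate bounds the Hölder norms of $u_t$, $\nabla u$ and $zD^2u$ on a spatially smaller cylinder. The bound is a constant times the sum of $\sup|u|$ and the Hölder norm of $Lu$. No condition is imposed on $\{z=0\}$.

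**4.1 Lemma.** *If $u$ is smooth and vanishes near $t=\frac12$, then for every $y_0\in\overline H$,*
$$\|Ju\|_{Z_1(y_0)}+\|u_t/\omega\|_{Z_1(y_0)}\le C\Big(\sup_{Z_2(y_0)}|u/\omega|+\|Lu/\omega\|_{Z_2(y_0)}\Big).$$

**Proof:** For bounded $z_0$, this follows from the quoted estimate and the classical interior one by a finite covering. If $n=1$, add a dummy variable. For large $z_0$, the substitution $y=y_0+\omega(y_0)\hat y$ makes $L$ uniformly parabolic with uniformly Lipschitz coefficients. The classical estimate then applies. ∎

**4.2 Lemma.** *Let $u$ be smooth on $(0,2]\times\overline H$, continuous up to $t=0$, and bounded above by a multiple of $1+|y|$. If $Lu\le0$ and $u(0,\cdot)\le0$, then $u\le0$.*

**Proof:** For large $M$, the function $\psi=e^{M\sqrt t}(1+|y|^2)$ satisfies $L\psi>0$. If the claim fails, then $u-\eta\psi$ has a positive maximum at a positive time for small $\eta>0$.

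At this maximum $L(u-\eta\psi)\ge0$. This holds also if $z=0$, since there the second order term and the tangential derivatives vanish, $\partial_z(u-\eta\psi)\le0$, and $b_n>0$. This contradicts $Lu\le0<L\psi$. ∎

### 4.2 Estimates Against Initial Values

The next result shows that every front in our class is stable, and not only the flat ones.

**4.3 Proposition.** *Let $u=w-\tilde w$ and $\varepsilon=\|\nabla(w_0-\tilde w_0)\|_{L^\infty}$. Then*
$$\sup_{(0,\infty)\times\overline H}|\nabla u|+\|Ju\|\le C\varepsilon.$$

**Proof:** Fix $y_0$. Put $\omega_0=\omega(y_0)$ and $\psi=(|y-y_0|^2+t\omega_0^2)^{1/2}$. We have
$$\psi_t\ge0,\qquad|\nabla\psi|\le1,\qquad|D^2\psi|\le C/\psi,\qquad z\le\omega_0^2+\psi,\qquad\omega\le\omega_0+\psi.$$
Hence $L\psi\ge-Ct^{-1/2}(\omega_0+\psi)$ for $t\le2$. For large $M$, the function $e^{M\sqrt t}(\omega_0+\psi)-\omega_0$ is therefore a supersolution. Its initial value is $|y-y_0|$. By Lemma 4.2, the function $U=u-u(0,y_0)$ satisfies
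$$|U|\le C\varepsilon\omega_0\qquad\text{on }Z_2(y_0).$$

By Proposition 3.1, the quantity
$$N=\sup_{(0,\infty)\times\overline H}\Big(|\nabla u|+\sqrt{t/(t+z)}\,|u_t|\Big)$$
is finite. Let $\chi(t)$ be smooth, equal to $0$ near $\frac12$ and to $1$ on $[1,2]$. Then $L(\chi U)=\chi'U$. Lemma 4.1 and (3.5) give
$$\|Ju\|+\|u_t/\omega\|\le C\eta N+C_\eta\varepsilon . \tag{4.1}$$

The rescalings $u(Rt,Ry)/R$ have the same $N$ and $\varepsilon$. Applying (4.1) to all of them gives $N\le C\eta N+C_\eta\varepsilon$. For small $\eta$ we obtain $N\le C\varepsilon$. Insert this into (4.1). ∎

### 4.3 Estimates Against the Inhomogeneity

**4.4 Proposition.** *Let $u$ be smooth on $(0,2]\times\overline H$, with $u/\omega$ bounded and $u=0$ for $t\le\frac54$. Then*
$$\|Ju\|\le C\|Lu/\omega\|.$$

**Proof:** For large $M$ we have $L(e^{M\sqrt t}\omega)\ge\omega$. Lemma 4.2 gives $\sup|u/\omega|\le C\sup|Lu/\omega|$. Now apply Lemma 4.1 at every $y_0$. ∎

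## 5. Non-Linear Estimates

We complete the proof of Theorem 1.4. By Proposition 3.1 only the factorial estimate remains, and by scaling it suffices to prove it at $t=2$.

The travelling wave $p\cdot y-Q(p)t$ comes from a datum in $\mathcal K_\lambda$. The difference $u=w-(p\cdot y-Q(p)t)$ solves
$$u_t=zA^{ij}(p+\nabla u)u_{ij}-Q(p+\nabla u)+Q(p). \tag{5.1}$$
Proposition 4.3 gives $\|Ju\|\le C\varepsilon$. Recall also that $\varepsilon\le C$.

In this section $L$ is the linearisation at $w$. For formal power series, $\ll$ denotes inequality of all coefficients.

### 5.1 Directions Tangent to the Boundary

We use Angenent's parameter trick [A2], as in [KL, Ki], with a deformation adapted to the weight $\omega$. Fix a smooth $\theta(t)$ with $\theta=0$ for $t\le\frac54$ and $\theta(2)=1$. For $\xi=(\xi_0,\xi',\xi_n)$ with $|\xi|\le1$ and small real $s$, put
$$g(z)=\Big(\omega\xi',\frac z\omega\xi_n\Big),\qquad\Phi_s(t,y)=\big(t+s\theta\xi_0,\ y+s\theta g(z)\big),\qquad u^s=u\circ\Phi_s .$$
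With $B_s=\mathrm{Id}+s\theta\,e_n\otimes g'$, the chain rule gives
$$\begin{aligned}
\nabla u^s&=B_s\,(\nabla u)\circ\Phi_s,\\
D^2u^s&=B_s\,\big((D^2u)\circ\Phi_s\big)\,B_s^T+s\theta\,\big(g''\cdot(\nabla u)\circ\Phi_s\big)\,e_n\otimes e_n,\\
u^s_t&=(1+s\theta'\xi_0)\,u_t\circ\Phi_s+s\theta'\,g\cdot(\nabla u)\circ\Phi_s .
\end{aligned}$$
Also $z\circ\Phi_s=z(1+s\theta\xi_n/\omega)$. Substituting these relations into (5.1), we obtain an identity
$$u_t^s/\omega=F(s,Ju^s). \tag{5.2}$$

Here $F(s,j)$ is a rational expression in $s$, $j$ and the functions
$$\theta,\quad\theta',\quad1/\omega,\quad g/\omega,\quad g',\quad zg''/\omega .$$
These functions have bounded norm by (3.5). The variable denominators of $F$ are powers of $1+s\theta g_n'$ and of $p_n+(B_s^{-1}\nabla u^s)_n$. At $(s,j)=(0,Ju)$ these equal $1$ and $w_z$, whose inverses have bounded norm. Every term of $F$ contains a component of $j$ as a factor.

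Therefore $F$ is holomorphic, with values in the complex Hölder algebra, on the set $|s|+\|j-Ju\|<c$. There it satisfies $\|F(s,j)\|\le C\|j\|$. By Cauchy's estimates,
$$F(s,Ju+\eta)=\sum_{i,l\ge0}s^iF_{il}(\eta,\dots,\eta),\qquad\|F_{il}\|\le C^{1+i+l},\qquad\|F_{i0}\|\le C^{1+i}\varepsilon,$$
where $F_{il}$ is $l$-linear.

Let $u_k=\frac1{k!}\partial_s^ku^s|_{s=0}$. For $k\ge1$, the function $u_k$ vanishes for $t\le\frac54$, and $u_k/\omega$ is bounded by Proposition 3.1.

Compare the coefficients of $s^k$ in (5.2). The term $F_{01}(Ju_k)$ combines with the left side to form $Lu_k/\omega$. All other terms involve only $Ju_i$ with $i<k$. By Proposition 4.4 and induction, the series $M(s)=\sum_{k\ge1}\|Ju_k\|s^k$ has finite coefficients and satisfies
$$M\ll C\,\frac{\varepsilon s+sM+M^2}{(1-Cs)(1-CM)} .$$

The coefficient of $s^k$ on the right involves only lower coefficients of $M$. So $M\ll\overline M$, where $\overline M(0)=0$ and $\overline M$ solves the corresponding equation. For $|s|\le c$, this equation is a contraction on a disc $|\overline M|\le C'\varepsilon|s|$. Hence $\overline M$ is holomorphic there, and
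$$\|Ju_k\|\le C^{1+k}\varepsilon.$$

The Taylor coefficients in $s$ of $(\nabla u)\circ\Phi_s=B_s^{-1}\nabla u^s$ obey a bound of the same form. At $t=2$, the $k$-th coefficient is $1/k!$ times the $k$-th derivative of $\nabla u$ in the fixed direction $(\xi_0,\omega\xi',\xi_nz/\omega)$. Polarisation in $\xi$ gives, at $t=2$,
$$\omega^{|\beta|}\Big(\frac z\omega\Big)^j\,\big|\partial_t^k\partial_{y'}^\beta\partial_z^j\nabla u\big|\le C^{1+N}N!\,\varepsilon,\qquad N=k+|\beta|+j. \tag{5.3}$$
For $z\ge1$ we have $z/\omega\ge\omega/2$, so (5.3) is the required estimate.

### 5.2 The Vertical Direction

For $0\le z\le1$ we read the TPE as an evolution equation in $z$. It is of Fuchsian type, as in [BG], and its singularity can be integrated out.

Put $P=\nabla'w$, $U=(P,Q)$ and $G(U)=(1+|P|^2)/Q=w_z$. By (1.3), the function $\mathcal R=w_t+Q$ equals $\kappa z(\operatorname{div}'P-Q_z)$. Since $\mathcal R_z=\partial_tG(U)+Q_z$, we get
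$$z\mathcal R_z+\mathcal R/\kappa=zf,\qquad f=\operatorname{div}'P+\partial_tG(U).$$
The only solution bounded at $z=0$ is $\mathcal R=z\,\mathcal Tf$, where
$$\mathcal Tf(t,y',z)=\int_0^1s^{1/\kappa}f(t,y',sz)\,ds .$$
Consequently
$$P_z=\nabla'G(U),\qquad Q_z=\operatorname{div}'P-\kappa^{-1}\mathcal T\big(\operatorname{div}'P+\partial_tG(U)\big). \tag{5.4}$$
The right sides contain only first derivatives in $t$ and $y'$.

We apply Cauchy's method of majorants. For a smooth function $f$, define the formal series
$$[f]=\sum_{\gamma\in\mathbb N_0^{1+n}}\ \sup_{t=2,\ 0\le z\le1}|\partial^\gamma f|\ \frac{X^\gamma}{\gamma!},\qquad X=(X_0,\dots,X_{n-1},\zeta).$$
The variables $X_0,\dots,X_{n-1},\zeta$ correspond to $t,y_1,\dots,y_{n-1},z$. We have $[f_1f_2]\ll[f_1][f_2]$, and $[\,\cdot\,]$ commutes with differentiation. Moreover $[\mathcal Tf]\ll[f]$, because each $z$-derivative only adds a factor $s\le1$ under the integral.

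Let $M$ be the sum of the series $[U_i]$ with their constant terms removed. Its coefficients are finite by Proposition 3.1. Since $U$ is bounded and $Q\ge c$, we have $[(\partial_iG)(U)]\ll C/(1-CM)$. So (5.4) gives
$$\partial_\zeta M\ll\frac C{1-CM}\sum_{i=0}^{n-1}\partial_{X_i}M .$$
Estimate (5.3) with $j=0$, and composition with the rational function $Q$, give
$$M|_{\zeta=0}\ll\phi(X_0+\dots+X_{n-1}),\qquad\phi(\sigma)=\frac{C\varepsilon\sigma}{1-C\sigma}.$$

By induction on the power of $\zeta$, we have $M\ll\overline M$, where $\overline M$ solves the same problem with equalities. This solution is given by
$$\overline M=\phi\Big(X_0+\dots+X_{n-1}+\frac{nC\zeta}{1-C\overline M}\Big).$$
Since $\varepsilon\le C$, the contraction principle shows that $\overline M$ is holomorphic on a polydisc of fixed radius, with $|\overline M|\le C\varepsilon|X|$.

Cauchy's estimates, composition with $G$, and the identity $\nabla w=(P,G(U))$ now give
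$$|\partial^\gamma\nabla w|\le C^{1+|\gamma|}\,\gamma!\,\varepsilon\qquad(t=2,\ 0\le z\le1,\ \gamma\ne0).$$
The case $\gamma=0$ is contained in Proposition 4.3. Together with (5.3), this proves Theorem 1.4. ∎
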